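\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{eucal}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\sk}{\mathscr K}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\am}{\mathsf a}
\newcommand{\jj}{\mathfrak j}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Links dense in moduli space]{Special Lagrangian cones whose links are dense in moduli space}
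\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge2$ we show that the Riemann surfaces of genus $g$ which occur as immersed links of special Lagrangian cones in $\C^3$ are dense in moduli space. The proof is a gluing construction in which solitons remove the branch points of a branched cover of the Clifford torus.
\end{abstract}

\maketitle

\section{Introduction}

A special Lagrangian cone in $\C^3$ is a three-dimensional cone calibrated by the real part of $\Omega=dx_1\wedge dx_2\wedge dx_3$ \cite{HL}. Such cones model the singularities of special Lagrangian threefolds. Their links are the special Legendrian surfaces of $\Sph^5$, which project to minimal Lagrangian surfaces in $\C P^2$. A link carries an induced conformal structure, so one can ask not only which genera occur but which Riemann surfaces occur.

A link of genus zero is a great sphere \cite{Yau}. Links of genus one are abundant, and are described by integrable systems methods \cite{Sh,Ha,Mc,CM}. The first links of higher genus are due to Haskins and Kapouleas \cite{HK}, who obtained infinitely many special Legendrian immersions in every odd genus. The published version of their paper also treats genus four. Their surfaces have thin necks and lie near the boundary of the moduli space $\Mg$. Recently Heller, Ouyang and Pedit \cite{HOP} constructed special Legendrian embeddings of the Fermat curves of large degree. Both constructions impose symmetries, which confine the conformal types to proper subvarieties of $\Mg$. By comparison, Bryant \cite{Br} showed that every closed Riemann surface immerses conformally and minimally in $\Sph^4$.

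We prove that special Legendrian surfaces occur in every genus and in every part of moduli space. The topology on $\Mg$ is the classical one.

\begin{mtheorem}\label{T:A}
For every $g\ge2$, the closed Riemann surfaces of genus $g$ which admit a conformal special Legendrian immersion into $\Sph^5$, without branch points, form a dense subset of $\Mg$.
\end{mtheorem}

\begin{mcorollary}\label{C:B}
Let $g\ge2$ and let $\mathcal U\subset\Mg$ be open and nonempty. There are infinitely many pairwise noncongruent special Lagrangian cones in $\C^3$ whose links are immersed, are not multiply covered, and have genus $g$ and conformal type in $\mathcal U$. If $g\ge3$ the cones can be chosen to have no symmetries.
\end{mcorollary}

Composition with the Hopf map gives the analogue of Theorem \ref{T:A} for minimal Lagrangian immersions in $\C P^2$. As in \cite{HK}, the links are immersed: we do not prove that they are embedded. Nor do we decide whether every Riemann surface occurs.

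Here is an outline of the construction. Branched covers of the Clifford torus are dense in $\Mg$ and are special Legendrian, so the whole problem is to remove their branch points. An infinitesimal deformation of such a cover is a function $f$ solving a Helmholtz equation. If the cover is $w=z^2$ near a branch point, then $f$ removes that point when it has no term $\Real(b_1z)$ and a nonzero term $\Real(b_3z^3)$. This condition is familiar from the work of Donaldson \cite{Do} and He \cite{He} on multivalued harmonic functions. A generic cover carries no such $f$, so we force one to appear.

The forcing comes from explicit special Legendrian cylinders which are asymptotic to the Clifford torus at both ends. They correspond to solitons of the Tzitz\'eica equation and are analogues of the bubbletons of \cite{SW}. A soliton of frequency $N$ has tails decaying like $e^{-N|t|}$. For large $N$ it is conformally thin, and it can be inserted in a flat cylinder of the cover with almost no change of conformal type. We insert a closed chain of solitons, so that each branch point is reached by two tails. The positions of the solitons and of the branch points are then adjusted until the forces balance and the two contributions to $b_1$ cancel. At that moment the two contributions to $b_3$ add up.

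The solitons degenerate as $N\to\infty$, but the gluing error is exponentially small. Hence polynomial bounds on the inverse of the linearized operator suffice, and we obtain these from an explicit complete system of Jacobi fields.

Several ingredients are borrowed. Solving modulo a finite-dimensional substitute kernel, which is then removed by balancing, is the method of \cite{HK} and its predecessors. The soliton formulae are classical (see \cite{KS,BCG}), and we verify them by the Baker--Akhiezer argument of \cite{Kr}. Products of eigenfunctions are a standard source of Jacobi fields in soliton theory. The passage of a tail across a branch point is described by Sommerfeld's two-valued diffraction solution \cite{So}. For the nonlinear step we combine the almost complex structure on the contact planes used in \cite{BR} with a variant of Hofer's equation \cite{Ho}. We also use the density of one-cylinder translation surfaces, due to Kontsevich and Zorich \cite{KZ,Zo}.

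Section \ref{S:slg} collects the facts we need about Legendrian surfaces. Section \ref{S:sol} describes the solitons and Section \ref{S:init} the initial surfaces. Section \ref{S:lin} contains the linear theory. In Section \ref{S:tails} we compute the effect of the tails, and in Section \ref{S:main} we prove the main results. Appendix \ref{A:covers} selects the branched covers, and Appendix \ref{A:pert} treats the perturbation of Legendrian maps with branch points.

\subsection*{Notation and conventions}
$N$ is a large integer. The constants $C$, and those implicit in $O(\cdot)$ and $o(\cdot)$, are independent of $N$ and of the parameter $y$ of Section \ref{S:init}. We write $A\lesssim B$ if $A\le N^CB$. We write $u=\Ot(B)$ if $u$ and its derivatives up to a fixed order, as high as we please, are $\lesssim B$ in absolute value.

Flat coordinates are denoted $w=t+is$, and we put $\partial=\partial_w$ and $\Delta=\partial_t^2+\partial_s^2$. The words ``above'' and ``below'' refer to $t$. We set $\zeta=e^{2\pi i/3}$ and $k_j=\zeta^{j-1}$ for $j=1,2,3$. For $K\in\C^*$ we put
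\[
e_K(w)=e^{Kw-3\bar w/K}=e^{\rho_Kt+i\sigma_Ks},\qquad \rho_K=K-3/K,\quad \sigma_K=K+3/K .
\]
These functions solve $(\Delta+12)e_K=0$.

\section{Special Legendrian surfaces and the Clifford torus}\label{S:slg}

\subsection*{The Lagrangian angle}
Let $\langle u,v\rangle=\sum u_j\bar v_j$, and let $\gamma_x(v)=\Imag\langle v,x\rangle$ be the contact form of $\Sph^5$. An immersion $Y$ of an oriented surface is \emph{Legendrian} if $Y^*\gamma=0$. Its \emph{Lagrangian angle} $\theta$ is then defined in oriented coordinates by
\[
\det(Y,Y_t,Y_s)\,dt\wedge ds=e^{i\theta}dA .
\]
It is \emph{special Legendrian} if $\theta=0$, which means that its cone is special Lagrangian.

A normal variation of a Legendrian immersion has the form $V=i(fY+dY(Z))$, with $f$ a function and $Z$ a vector field. Extend the definition of $\theta$ to nearby maps as the argument of the determinant. Then
\begin{equation}\label{E:var}
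\delta(Y^*\gamma)=df-2Z^\flat,\qquad \delta\theta=3f+\dv Z .
\end{equation}
Both identities follow from Cartan's formula. For the second, note that the variation of the cone is $i$ times a tangent field of divergence $3f+\dv Z$. We write $V_f$ for the Legendrian variation, given by $Z=\frac12\nabla f$. It has $\delta\theta=\frac12(\Delta_Y+6)f$, where $\Delta_Y$ is the induced Laplacian. If the induced metric is $2h|dw|^2$, this reads
\begin{equation}\label{E:L}
\delta\theta=Lf/4h,\qquad L=\Delta+12h .
\end{equation}

\subsection*{Conservation laws}
The \emph{Killing potential} of $\xi\in\mathfrak{su}(3)$ is $f_\xi(x)=\Imag\langle\xi x,x\rangle$. The form $\iota_\xi\Omega$ is exact, and a Legendrian map pulls it back to $if_\xi e^{i\theta}dA$. On a closed surface we therefore have
\begin{equation}\label{E:noether}
\int f_\xi\sin\theta\,dA=0 .
\end{equation}
For diagonal $\xi$ we need the local version. Let $P=x_1x_2x_3$. Then $d(P\,dx_1/x_1)$ pulls back to $(|Y_2|^2-|Y_3|^2)e^{i\theta}dA$, and cyclically. Hence the complex-valued $1$-form $\Phi=\sum_jk_j\Imag(P\,dx_j/x_j)$ satisfies
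\begin{equation}\label{E:dPhi}
Y^*d\Phi=(\zeta^2-\zeta)\Big(\sum_jk_j|Y_j|^2\Big)\sin\theta\,dA .
\end{equation}
The real and imaginary parts of $\sum k_j|x_j|^2$ span the diagonal Killing potentials.

\subsection*{Graphs over the Clifford torus}
The Clifford torus is parametrized by the map $Y_0$ with components $3^{-1/2}e^{k_jw-\bar w/k_j}$. It is special Legendrian with $h=1$, and $2\pi/\sqrt3$ and $2\pi i$ are among its periods. Translations of $w$ correspond to diagonal elements of $\mathrm{SU}(3)$.

For a small real function $u$ we define the \emph{graph} $Y_0[u]$ by
\[
Y_0[u]_j=\sqrt{(1+v_j)/3}\;e^{i\phi_j},\qquad v_j=2\Imag(\bar k_ju_w),\quad \phi_j=u+2\Imag(k_jw).
\]
We have
\begin{equation}\label{E:sums}
\sum v_j=0,\quad \sum v_j^2=6|u_w|^2,\quad \sum k_jv_j=-3iu_w,\quad \sum k_j\,d\phi_j=3i\,d\bar w .
\end{equation}
It follows that $(w,u,u_w)$ are local coordinates on $\Sph^5$ near the torus, in which $\gamma=du-2\Real(u_wdw)$. So graphs are Legendrian, and every Legendrian immersion $C^1$-close to $Y_0$ is a reparametrized graph. The derivative of $Y_0[u]$ at $u=0$ is $V_u$.

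\begin{lemma}\label{L:flux}
Along a fixed closed curve,
\[
\oint Y_0[u]^*\Phi=\frac i{\sqrt3}\Big(\oint d\bar w+\frac32Q(u,u)\Big)+O(\|u\|_{C^2}^3),
\]
where $Q(u,v)=\oint(u_wv_w\,dw-3uv\,d\bar w)$. The integrand of $Q$ is closed wherever $u$ and $v$ are annihilated by $\Delta+12$.
\end{lemma}

\begin{proof}
The pullback of $\Phi$ is $|P|\sum k_j(\cos3u\,d\phi_j+\frac12\sin3u\,d\log(1+v_j))$. By \eqref{E:sums} this equals
\[
\tfrac{i}{\sqrt3}\left(d\bar w-\tfrac32(|u_w|^2+3u^2)\,d\bar w-\tfrac32u\,du_w\right)
\]
up to cubic terms. Integrating the last term by parts gives the formula. The final assertion follows by differentiation.
\end{proof}

\section{The soliton cylinders}\label{S:sol}

\subsection*{The eigenfunctions}
Fix $\ell\in2\pi\Z$ with $\ell>0$, and let $\nu=N+O(1)$ satisfy $\nu\ell\in2\pi\Z$. We work on the cylinder $\C/i\ell\Z$. Define $p>\sqrt3$ by $\sigma_p=\nu$, and put $q=-3/p$ and $\kappa=\rho_p=\sqrt{\nu^2-12}$. Then $e_p=e^{\kappa t+i\nu s}$ and $e_q=\bar e_p$. Let
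\[
R(x)=\frac{1-3x+3x^2}{1+3x+3x^2},\qquad \alpha=\frac1{1-\zeta}=\frac{e^{i\pi/6}}{\sqrt3}.
\]
We have $R(-x)=1/R(x)$, $R(1/(3x))=R(x)$, and
\begin{equation}\label{E:R}
R(\alpha x)=\frac{(1-x)(1-e^{i\pi/3}x)}{(1+x)(1+e^{i\pi/3}x)}.
\end{equation}
Set $c=|R(\alpha q/p)|^{-1}=|R(\alpha p/q)|^{-1}$. By \eqref{E:R},
\[
c^2=\frac{\kappa^2(\kappa^2+3)}{(\kappa^2+12)(\kappa^2+9)},
\]
so $c<1$ and $(1-c)^{-1}\lesssim1$. With $E=ce_p$, $R_1=R(k/p)$ and $R_2=R(k/q)$, define
\begin{gather*}
\tau=1+E+\bar E+e^{2\kappa t}=2e^{\kappa t}\hat\tau,\qquad \hat\tau=\cosh\kappa t+c\cos\nu s,\\
h=1+2\partial\bar\partial\log\tau,\qquad
\Psi_k=e^{kw-\bar w/k}\,\frac{1+R_1E+R_2\bar E+R_1R_2e^{2\kappa t}}{\tau}.
\end{gather*}
Direct differentiation gives
\[
h\hat\tau^2=(\cosh\kappa t-2c\cos\nu s)^2+3\Big(\frac{\kappa^2}{\kappa^2+9}-c^2\cos^2\nu s\Big).
\]
The last term is at least $C^{-1}N^{-2}$. Hence $h>0$, $1/h\lesssim1$, and $h-1=\Ot(e^{-\kappa|t|})$.

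\begin{lemma}\label{L:lax}
The function $\Psi=\Psi_k$ satisfies
\[
\partial\bar\partial\Psi=-h\Psi,\qquad
h\,\partial^2\Psi=\partial h\,\partial\Psi-k^3\bar\partial\Psi,\qquad
h\,\bar\partial^2\Psi=\bar\partial h\,\bar\partial\Psi+k^{-3}\partial\Psi .
\]
\end{lemma}

\begin{proof}
Pair each of the four points $k_*\in\{p\alpha,p\bar\alpha,q\alpha,q\bar\alpha\}$ with the simple pole $k_*'=-\bar k_*$ of $\Psi_k$. The two points have the same cube, and the ratio of the values of $e^{kw-\bar w/k}$ at $k_*$ and $k_*'$ is $e_p$ or $e_q$. One of $R_1,R_2$ vanishes at $k_*$. By the choice of $c$, the other satisfies $R_i(k_*')=c^2R_i(k_*)$. Consequently
\begin{equation}\label{E:res}
\operatorname{Res}_{k_*'}\Psi=\mathrm{const}\cdot\Psi_{k_*},
\end{equation}
with constants independent of $w$.

The conditions \eqref{E:res} are preserved by $\partial$, by $\bar\partial$, and by multiplication by $k^{\pm3}$ or by functions of $w$. Suppose they hold for $e^{kw-\bar w/k}\varphi$, where $\varphi$ is analytic in $w$ and rational in $k$, has at most simple poles at the $k_*'$ and no others, and vanishes at $k=0$ or at $k=\infty$. Then $\varphi=0$. Indeed, as $t\to-\infty$ the conditions bound each residue of $\varphi$ by $o(1)$ times the largest one.

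The function $e^{-kw+\bar w/k}\Psi_k$ is $1-2k^{-1}\partial\log\tau+O(k^{-2})$ at $\infty$, and is $1+2k\bar\partial\log\tau+O(k^2)$ at $0$. So the vanishing criterion applies to $\partial\bar\partial\Psi+h\Psi$. It also applies to $\partial^2\Psi+k^3h^{-1}\bar\partial\Psi-b\,\partial\Psi$, if $b(w)$ is chosen to cancel the term of order $k$ at $\infty$. The terms of order $k$ at $0$ then give $b=\partial h/h$. The third equation is obtained by exchanging the roles of $0$ and $\infty$.
\end{proof}

If $k'^3=-k^3$, Lemma \ref{L:lax} shows that
\[
\mathcal B(k,k')=\Psi_k\Psi_{k'}+h^{-1}(\partial\Psi_k\bar\partial\Psi_{k'}+\bar\partial\Psi_k\partial\Psi_{k'})
\]
is independent of $w$, and that
\begin{equation}\label{E:prod}
L(\Psi_k\Psi_{k'})=4h\,\mathcal B(k,k') .
\end{equation}
Letting $t\to-\infty$ gives $\mathcal B(k,-k)=3$. If $k'=-\zeta^{\pm1}k$, then $\mathcal B(k,k')$ is $e_{k+k'}$ times a bounded function on $\C$. It therefore vanishes for generic $k$, and hence for all $k$.

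\subsection*{The immersions $Y_\nu$}

\begin{prop}\label{P:soliton}
Let $Y_\nu=3^{-1/2}(\Psi_{k_1},\Psi_{k_2},\Psi_{k_3})$.
\begin{enumerate}
\item[(i)] $Y_\nu$ is a special Legendrian immersion of $\C/i\ell\Z$ with metric $2h|dw|^2$, and $Y_\nu=\Ot(1)$.
\item[(ii)] There is $\delta\in\C$ with $\delta=O(1/N)$ such that the following holds when $|t|$ is bounded below by a positive constant. After a reparametrization within $\Ot(e^{-\kappa|t|})$ of the identity, $Y_\nu$ is the graph of a function $G^-$ over $Y_0$ for $t<0$, and of a function $G^+$ over $Y_0(\cdot+\delta)$ for $t>0$. Moreover
\[
G^\mp=\Real(\Gamma^\mp e_{\pm p})+\Ot(e^{-2\kappa|t|}),\qquad |\Gamma^\mp|=(72+o(1))N^{-3}.
\]
\item[(iii)] The diagonal Killing potentials of $Y_\nu$ have a basis $\chi_1,\chi_2$, related to a fixed basis by a matrix which is $\lesssim1$ together with its inverse, such that $L\chi_i=0$ and $\chi_i=\Ot(e^{-\kappa|t|})$. For $\chi=x_1\chi_1+x_2\chi_2$ and every $t$,
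\[
|x_1|+|x_2|\lesssim\cosh\kappa t\,\big(\|\chi(t,\cdot)\|_{L^2}+\|\chi_t(t,\cdot)\|_{L^2}\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $|k|=1$ we have $\bar R_1=1/R_2$, so $\bar\Psi_k=\Psi_{-k}$. The relations $\mathcal B(k_i,-k_j)=3\delta_{ij}$ then say that the matrix $(Y_\nu,h^{-1/2}\partial Y_\nu,h^{-1/2}\bar\partial Y_\nu)$ is unitary. Thus $Y_\nu$ is conformal and Legendrian, with the stated metric. The determinant of this matrix is constant by Lemma \ref{L:lax}. Letting $t\to-\infty$ gives $\theta=0$.

(ii) As $t\to+\infty$, $Y_\nu$ is asymptotic to $\operatorname{diag}(R_1R_2(k_j))\,Y_0$. By (i) this diagonal matrix lies in $\mathrm{SU}(3)$. It is within $O(1/N)$ of the identity, and so it defines $\delta$.

The coordinate $u$ of a graph is the mean of the three arguments $\phi_j$. Hence $G^-=\Imag(m_1E+m_2\bar E)$ to first order in $E$, where $m_i$ is the mean of $R_i(k_j)-1$ over $j$. Since $R(x)=1-6x+18x^2-36x^3+\cdots$ and $R_2=R(-1/(pk))$, we find
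\[
m_1=-36p^{-3}+O(p^{-6}),\qquad m_2=36p^{-3}+O(p^{-6}).
\]
This gives $G^-$. The identity $\Psi_k(w)=R_1R_2\Psi_{-k}(-w)$ gives $G^+$ in the same way.

(iii) The functions $3|Y_{\nu,j}|^2-1=\Psi_{k_j}\Psi_{-k_j}-1$ lie in $\ker L$ by \eqref{E:prod}. Multiplying out,
\[
\hat\tau^2(\Psi_{k_j}\Psi_{-k_j}-1)=c\,(\Real n_j)\cosh\kappa t\cos\nu s+c\,(\Imag n_j)\sinh\kappa t\sin\nu s+\mathrm{const},
\]
where $n_j=R_1(k_j)+R_1(k_j)^{-1}-2=36k_j^2p^{-2}+O(p^{-4})$. We can therefore choose $\chi_1$ and $\chi_2$ with $\hat\tau^2\chi_1=\cosh\kappa t\cos\nu s+\mathrm{const}$ and $\hat\tau^2\chi_2=\sinh\kappa t\sin\nu s+\mathrm{const}$. The lower bound follows by taking Fourier coefficients of $\hat\tau^2\chi$ and of its $t$-derivative.
\end{proof}

\subsection*{Jacobi fields}
Call $K$ \emph{admissible} if $\sigma_K\ell\in2\pi\Z$. Then $\sigma_K$ is rational, so $\rho_K^2=\sigma_K^2-12\ne0$, and either $K$ is real or $|K|=\sqrt3$. The four values $\pm p,\pm q$ are \emph{resonant}. The other admissible values are \emph{regular}. We use the Wronskian
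\[
W(u,v)=\int_0^\ell(uv_t-u_tv)\,ds .
\]
For admissible $K,K'$, the number $W(e_K,e_{K'})$ is $-2\rho_K\ell$ if $K'=-K$ and is zero otherwise.

\begin{lemma}\label{L:jacobi}
For regular $K$ let $J_K=\Psi_{\alpha K}\Psi_{\bar\alpha K}$. Then $LJ_K=0$, and the following hold uniformly in $K$.
\begin{enumerate}
\item[(i)] $J_K/e_K=1+\sum_{i=1}^{16}m_i(K)\varphi_i(w)$, where $\varphi_i=\Ot(1)$ does not depend on $K$ and $|m_i(K)|\lesssim(1+|\sigma_K|)^{-1}$.
\item[(ii)] Up to $\Ot(e^{-\kappa|t|})$, the quotient $J_K/e_K$ equals $1$ for $t<0$ and a constant $T_K$ for $t>0$. We have $|T_K^{\pm1}|\lesssim1$ and $|T_K^{\pm1}-1|\le C(1+|\sigma_K|)^C/N$.
\item[(iii)] $W(J_K,J_{K'})=W(e_K,e_{K'})$ and $W(J_K,\chi_i)=W(\chi_1,\chi_2)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\bar\alpha=-\zeta\alpha$, \eqref{E:prod} gives $LJ_K=0$. Let the $\varphi_i$ be the sixteen terms of $\tau\cdot\tau$, divided by $\tau^2$. Then each $m_i+1$ is a product of some of the four numbers $R(\alpha x),R(\bar\alpha x)$ with $x\in\{K/p,K/q\}$, and $T_K$ is the product of all four.

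Replacing $K$ by $3/K$ permutes and inverts these numbers, so assume $|K|\ge\sqrt3$. Then $|K|$ is comparable to $1+|\sigma_K|$. The factors with $x=K/q$ are $1+O(N^{-1}|K|^{-1})$. The number $x=K/p$ is either $O(1/N)$, or real and at distance at least $1/(CN)$ from $\pm1$. By \eqref{E:R} the corresponding factors and their inverses are $O(N)$, and they are $1+O(\min(|x|,|x|^{-1}))$ if $|x|\notin[\frac12,2]$. This proves (i) and (ii).

Wronskians of solutions do not depend on $t$, and $W(J_K,J_{K'})$ is $e^{(\rho_K+\rho_{K'})t}$ times a bounded function. If $\Real(\rho_K+\rho_{K'})\ne0$ it must vanish. Otherwise we evaluate it by letting $t\to-\infty$. The Wronskians involving $\chi_i$ tend to zero at one end or the other.
\end{proof}

\section{Construction of the initial surfaces}\label{S:init}

\subsection*{The branched cover}
A holomorphic $1$-form $\omega=dw$ on a Riemann surface defines flat coordinates. Near a simple zero we use a coordinate $z$ with $w=z^2$, and smoothness always refers to $z$. There the equation $(\Delta+12)u=0$ means $u_{z\bar z}=-12|z|^2u$. We will use the following fact several times:
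\begin{equation}\label{E:div}
\text{if }u_{z\bar z}=\mathrm{const}\cdot|z|^2u,\text{ then }(u_z-u_z(0))/z\text{ is smooth.}
\end{equation}
Indeed $u$ is a convergent series in $z$ and $\bar z$, and $\partial_{\bar z}u_z$ is divisible by $z$. For real $u$ we write $b_i(u)=2\partial_z^iu(0)/i!$.

The next lemma is proved in Appendix \ref{A:covers}.

\begin{lemma}\label{L:base}
Every nonempty open subset of $\Mg$, $g\ge2$, contains a surface $\Sigma$ with a holomorphic $1$-form $\omega$ which has simple zeros and the following properties.
\begin{enumerate}
\item[(i)] The periods of $\omega$ generate $H\Z+2\pi i\Z$, where $H$ is a positive integer multiple of $2\pi/\sqrt3$.
\item[(ii)] For some $n$ the zeros lie on distinct levels of $t:\Sigma\to\R/H\Z$, all in $(H/n)\Z$. As $t$ crosses the critical values, the regular fibres alternate between one circle and two circles.
\item[(iii)] The kernel of $\Delta+12$ on $\Sigma$ is spanned by the six off-diagonal Killing potentials of the map $Y_0(w)$.
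\end{enumerate}
\end{lemma}

We fix such a pair $(\Sigma,\omega)$, write $H/n=20d$, and put
\[
\eps=e^{-2Nd}.
\]
Cut $\Sigma$ along the levels $t=20dm$, $m\in\Z/n$. Between consecutive levels lies either one \emph{wide} cylinder or a pair of \emph{narrow} cylinders. All wide cylinders have the same circumference $\ell_0$. Narrow ones have smaller circumference, and all circumferences lie in $2\pi\Z$.

On each stretch where the fibres are disconnected we choose one of the two strands. This gives a closed chain of cylinders $C_m$, with $C_m$ between the levels $m$ and $m+1$. To $C_m$ we assign the frequency
\[
\nu_m=N+2\pi/\ell_0\ \text{ if $C_m$ is wide},\qquad \nu_m=N\ \text{ if $C_m$ is narrow},
\]
and the corresponding data $p_m,\kappa_m,\delta_m,\Gamma_m^\pm$ of Section \ref{S:sol}.

The cylinders $C_{m-1}$ and $C_m$ meet along a loop $\lambda_m$, of length $\ell_m'$ say. We call the level $m$ \emph{critical} if it contains a zero. In that case the level set is a figure eight, and $\lambda_m$ is one of its two loops. Of the four sectors at the zero, two opposite ones belong to the wide cylinder and one belongs to each narrow cylinder.

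We take the zero as the base point of $\lambda_m$, or any point if the level is not critical. Let $w_m$ be the flat coordinate on $C_{m-1}$ and on $C_m$ which runs from $0$ to $i\ell_m'$ along $\lambda_m$. On $C_m$ we have $w_m-w_{m+1}=D_m$, a constant with real part $20d$.

\subsection*{The parameters}
Let $y=(y_m^\pm)\in\C^{2n}$ satisfy $y_0^+=0$ and range over a fixed bounded set, to be chosen in Section \ref{S:main}. It prescribes the amplitudes $a_m^+$ and $a_m^-$ of the tails which reach the level $m$ from above and from below.

\begin{lemma}\label{L:param}
There are $x,U_m,V_m\in\C$, depending continuously on $y$, such that the numbers $a_m^\pm=\exp(x+y_m^\pm)$ satisfy
\begin{gather*}
a_m^+=\Gamma_m^-e_{p_m}(-U_m),\qquad a_{m+1}^-=\Gamma_m^+e_{-p_m}(V_m),\\
\sum_m(U_m+V_m+\delta_m-D_m)=0 .
\end{gather*}
Moreover $U_m$ and $V_m$ are $D_m/2+O(N^{-1}\log N)$, and $\am:=|e^x|$ satisfies $\eps^5\lesssim\am\lesssim\eps^5$.
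\end{lemma}

\begin{proof}
Write $x=-10Nd+x'$ and $U_m=D_m/2+t+is$. The first equation holds if $\kappa_mt+i\nu_ms=c_m-x'-y_m^+$, where $c_m$ is a constant with real part $O(\log N)$ and imaginary part in $[0,2\pi)$. We solve for $V_m$ in the same way. The last equation is then a pair of nondegenerate linear equations for $\Real x'$ and $\Imag x'$, and it gives $x'=O(\log N)$.
\end{proof}

\subsection*{The initial maps}
Define $v_m\in\C$ by $v_0=0$ and $v_{m+1}-v_m=U_m+V_m+\delta_m-D_m$. Move the base point of $\lambda_m$ by $v_m=o(1)$, keeping the periods of $\omega$ fixed. This changes only the heights and twists of the cylinders, and $Y_0(w)$ remains a well-defined branched cover of the torus.

Now replace $C_m$ by the cylinder of the same circumference with coordinate
\[
w=w_m-U_m=w_{m+1}+V_m .
\]
We call the new cylinder $C_m$ again, and from now on $t$ on $C_m$ refers to this coordinate. Its ends lie at $|t|=10d+o(1)$. The resulting translation surface $M$ converges to $\Sigma$ as $N\to\infty$. We identify $M$ with $\Sigma$ by diffeomorphisms which depend continuously on $y$ and are translations near the zeros and on the sets $\{|t|\le9d\}\subset C_m$, so that the flat structures converge smoothly. All norms on $M$ are taken in a fixed smooth metric.

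We define $Y:M\to\Sph^5$ as follows. Outside the sets $\{|t|\le9d\}$ it is the branched cover of the torus. On $\{|t|\le8d\}\subset C_m$ it is $Y_{\nu_m}$, multiplied by the diagonal element of $\mathrm{SU}(3)$ which matches its lower end with the cover. The upper end then matches too, by the definition of $v_m$. On the \emph{transition regions} $8d\le|t|\le9d$ we multiply the functions $G^\pm$ of Proposition \ref{P:soliton}(ii) by a cut-off function $\psi(t)$, equal to $1$ near $|t|=8d$ and to $0$ near $|t|=9d$. We cut off the reparametrizations in the same way.

Then $Y$ is Legendrian, $Y=\Ot(1)$, and $Y$ is an immersion except at the zeros. By Lemma \ref{L:param}, the leading terms of the tails above and below the level $m$ are
\[
\mathcal T_m^+=\Real\big(a_m^+e_{p_m}(w_m)\big),\qquad \mathcal T_m^-=\Real\big(a_m^-e_{-p_{m-1}}(w_m)\big).
\]
The Lagrangian angle of $Y$ is supported in the transition regions. There the tails are $\Ot(\eps^4)$, and
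\begin{equation}\label{E:theta}
\theta=\tfrac14(\Delta+12)(\psi\mathcal T_m^\pm)+\Ot(\eps^8).
\end{equation}

Let $h$ on $M$ be the soliton conformal factor on each set $\{|t|\le8d\}$, cut off to $1$ across the transition regions. Put $L=\Delta+12h$. The operators $\frac12(\Delta_Y+6)$ and $L/4h$ agree outside the transition regions, and inside them their coefficients differ by $\Ot(\eps^4)$.

Finally fix a small $\varrho<\min(d/4,1)$. For each critical level $m$ let $\psi_m$ be a cut-off function at the zero, equal to $1$ for $|w|\le\varrho$ and supported in $|w|<2\varrho$.

\section{The linearized equation}\label{S:lin}

\subsection*{The linearized equation on a soliton}

\begin{prop}\label{P:cyl}
On a soliton cylinder, let $r\in H^j$ be supported in $|t|\le5d$ and satisfy $\iint r\chi_i\,dt\,ds=0$ for $i=1,2$. There is a solution of $Lf=r$ on $|t|<8d$, linear in $r$, with $\|f\|_{H^{j+2}(|t|\le7d)}\lesssim\|r\|_{H^j}$.
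\end{prop}

\begin{proof}
Write the equation as $(\partial_t-\mathcal A)\mathbf f=(0,r)$ for the Cauchy data $\mathbf f=(f,f_t)$, which lie in $\mathcal H=H^1\times L^2$ of the circle. We allow complex values and take the real part at the end. We regard $W$ as a bilinear form on $\mathcal H$.

\emph{Completeness.} After normalization, the vectors $\mathbf e_K=e^{i\sigma_Ks}(1,\rho_K)$ with $K$ admissible form a Riesz basis of $\mathcal H$. The regular ones span a closed subspace $\mathcal H'$ of codimension four. Define $\mathcal U_t:\mathcal H'\to\mathcal H$ by
\[
\mathcal U_t\mathbf e_K=e^{-\rho_Kt}(J_K,\partial_tJ_K).
\]
By Lemma \ref{L:jacobi}(i), $\mathcal U_t$ is the inclusion plus an operator which gains one derivative. It is therefore Fredholm of index $-4$. Its norm, and that of $\partial_t\mathcal U_t$, is $\lesssim1$ at each Sobolev level.

By Lemma \ref{L:jacobi}(iii), $\mathcal U_t$ preserves $W$. Its $W$-adjoint $\mathcal U_t^\dagger:\mathcal H\to\mathcal H'$ is thus a left inverse, and it obeys the same bounds by duality. Hence $\Pi_t=1-\mathcal U_t\mathcal U_t^\dagger$ is a projection onto the $W$-orthogonal complement $\mathcal S_t$ of the range of $\mathcal U_t$, and $\dim\mathcal S_t=4$.

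\emph{The regular modes.} Write $\mathcal U_t^\dagger(0,r)=\sum r_K(t)\mathbf e_K$, and solve $A_K'=\rho_KA_K+r_K$ on $|t|\le8d$. We integrate from the lower end if $\Real\rho_K\le0$ and from the upper end otherwise. Then $\mathcal U_t\sum A_K\mathbf e_K$ has norm $\lesssim\|r\|_{L^2}$, and it solves the equation with right side $(1-\Pi_t)(0,r)$.

\emph{The resonant modes.} Differentiating the relations which define $\mathcal S_t$ shows that $\partial_t-\mathcal A$ preserves smooth sections of $\mathcal S_t$. The sections $\mathbf x_i=\cosh\kappa t\,(\chi_i,\partial_t\chi_i)$ lie in $\mathcal S_t$. By Proposition \ref{P:soliton}(iii) they are $\Ot(1)$, and so is the inverse of their $L^2$ Gram matrix.

Take the dual basis of their span, apply $(u,v)\mapsto(v,-u)$, and project by $\Pi_t$. This gives sections $\mathbf x_i^*=\Ot(1)$ of $\mathcal S_t$ with $W(\mathbf x_i^*,\mathbf x_j)=\delta_{ij}$. Since $W(\mathbf x_1,\mathbf x_2)=0$, the four sections form a basis whose coordinate functionals are $\lesssim1$. We have
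\begin{align*}
(\partial_t-\mathcal A)\mathbf x_i&=\kappa\tanh(\kappa t)\,\mathbf x_i,\\
(\partial_t-\mathcal A)\mathbf x_i^*&=-\kappa\tanh(\kappa t)\,\mathbf x_i^*+\textstyle\sum_jm_{ij}\mathbf x_j,
\end{align*}
with $|m_{ij}|\lesssim1$. The second line follows by differentiating $W(\mathbf x_i^*,\mathbf x_j)$.

For $\sum(u_i\mathbf x_i^*+v_i\mathbf x_i)$, the equation with right side $\Pi_t(0,r)$ becomes
\[
\Big(\frac{u_i}{\cosh\kappa t}\Big)'=-\int_0^\ell r\chi_i\,ds,\qquad (v_i\cosh\kappa t)'=g_i\cosh\kappa t ,
\]
where $|g_i|\lesssim|u_1|+|u_2|+\|r(t,\cdot)\|_{L^2}$. By hypothesis the first equation has a solution vanishing at both ends. Integrating from the nearer end gives $|u_i|\lesssim\|r\|_{L^2}$. Integrating the second equation from $t=0$ gives $|v_i|\lesssim\|r\|_{L^2}$.

Adding the two parts, we get a weak solution with $\|f\|_{L^2}\lesssim\|r\|_{L^2}$. Interior elliptic estimates finish the proof.
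\end{proof}

\subsection*{The substitute kernel}
We use the following spaces of functions on $M$.
\begin{itemize}
\item $\sk_0$ consists of the off-diagonal Killing potentials, multiplied by a fixed nonnegative bump function. The bump function is supported in a narrow cylinder not belonging to the chain, away from the discs $|w|\le2\varrho$.
\item $\sk[m]$ is the span of $\chi_1,\chi_2$ on $C_m$, multiplied by a nonnegative cut-off function which is $1$ near $t=0$ and is supported in $|t|<d$.
\item For critical $m$, $\sk'[m]=\{\frac14L(\psi_m\varphi_b):b\in\C\}$, where
\[
\varphi_b=\Real(bz)\,\frac{\sin(\sqrt{12}\,|w|)}{\sqrt{12}\,|w|}.
\]
Here $L\varphi_b=0$, $b_1(\varphi_b)=b$ and $b_3(\varphi_b)=0$. We use $b$ as the coordinate on $\sk'[m]$.
\end{itemize}
Let $\sk$ be the direct sum of all these spaces. By Proposition \ref{P:soliton}(iii), the pairing $\int\beta\chi\,dA$ between $\sk[m]$ and the diagonal Killing potentials has inverse $\lesssim1$.

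\subsection*{Solving the linearized equation globally}
Let $M^{\rm out}$ be the complement in $M$ of the sets $\{|t|<4d\}\subset C_m$.

\begin{prop}\label{P:global}
Fix $j$, and let $r\in H^j(M)$ vanish on the discs $|w|<\varrho/2$. There are $f\in H^{j+2}(M)$ and $\beta\in\sk_0\oplus\bigoplus_m\sk[m]$, linear in $r$ and continuous in $y$, with
\[
Lf=r+4h\beta,\qquad \|f\|_{H^{j+2}}+|\beta|\lesssim\|r\|_{H^j}.
\]
If $r$ is supported in $M^{\rm out}$, then also $\|f\|_{H^{j+2}(M^{\rm out})}\le C\|r\|_{H^j}$.
\end{prop}

\begin{proof}
\emph{Step 1.} Given a source supported in $\{|t|\le5d\}\subset C_m$, add $4h\beta$ with $\beta\in\sk[m]$ to make it orthogonal to the $\chi_i$. Apply Proposition \ref{P:cyl}, and cut off the solution in $6d\le|t|\le7d$. With a partition of unity, this replaces any source by one supported in $M^{\rm out}$, at the cost of a factor $N^C$.

\emph{Step 2.} Let $r$ be supported in $M^{\rm out}$, with $\|r\|_{H^j}=1$. By Lemma \ref{L:base}(iii) and the convergence of $M$ to $\Sigma$, we can solve $(\Delta+12)\varphi=r+4\beta$ with $\beta\in\sk_0$ and $\|\varphi\|_{H^{j+2}}+|\beta|\le C$. On $\{|t|<4d\}\subset C_m$ we have $\varphi=\sum A_Ke_K$, summed over admissible $K$, with $|A_K|\le Ce^{-7d|\Real\rho_K|/2}$. Summing now over regular $K$ only, set
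\begin{gather*}
\hat\varphi=\sum_{\Real\rho_K\le0}A_KJ_K+\sum_{\Real\rho_K>0}A_KT_K^{-1}J_K,\\
\varphi^+=\sum_{\Real\rho_K\le0}A_K(T_K-1)e_K,\qquad
\varphi^-=\sum_{\Real\rho_K>0}A_K(T_K^{-1}-1)e_K .
\end{gather*}
On $|t|\le3d$ we have $L\hat\varphi=0$ and $\hat\varphi=\Ot(1)$. By Lemma \ref{L:jacobi}(ii), $\varphi^\pm$ is $O(1/N)$ in every $C^k$ norm on $\pm t\ge0$. On $2d\le\pm t\le3d$ we have $\hat\varphi-\varphi-\varphi^\pm=\Ot(e^{-Nd/2})$. This bound includes the omitted resonant terms.

Replace $\varphi$ by $\hat\varphi$ on $|t|\le2d$ and by $\varphi+\varphi^\pm$ on $3d\le\pm t\le4d$. Interpolate between the two, cut off $\varphi^\pm$ in $4d\le|t|\le5d$, and take the real part. The error in the equation has two parts. One is $O(1/N)$ in $H^j$ and is supported in $M^{\rm out}$. The other is exponentially small, and it includes the terms containing $h-1$. Step 1 moves the second part into $M^{\rm out}$, where it remains exponentially small.

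We have solved the equation up to an error of norm $O(1/N)$ supported in $M^{\rm out}$, with both of the asserted bounds. A Neumann series completes the proof.
\end{proof}

\section{The effect of the tails}\label{S:tails}

Let $c_m^+$ be the circle $t=-37d/4$ in $C_m$, and let $c_m^-$ be the circle $t=37d/4$ in $C_{m-1}$. These circles are oriented by $s$. They lie on either side of the level $m$, in the region where $Y$ maps to the torus, and they avoid the supports of the elements of $\sk$. Define
\[
I_m=\int_0^{\ell_m'}e^{i(\nu_m-\nu_{m-1})s}\,ds .
\]
This number does not depend on $N$. It is nonzero, because either $\nu_m=\nu_{m-1}$, or $|\nu_m-\nu_{m-1}|=2\pi/\ell_0$ and $0<\ell_m'<\ell_0$.

\begin{prop}\label{P:tails}
There are nonzero constants $B_m^\pm$ for the critical levels, independent of $N$ and $y$, with the following property. There are a function $f$ on $M$ and an element $\beta_1\in\sk$, both $\Ot(\eps^4)$ and continuous in $y$, such that:
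\begin{enumerate}
\item[(i)] $\theta+Lf/4h=\beta_1+\Ot(\eps^8)$. On the discs $|w|<\varrho$ we have $Lf=0$ and $b_1(f)=0$.
\item[(ii)] For critical $m$, the component of $\beta_1$ in $\sk'[m]$ is
\[
-\sqrt{N/\pi}\,\big(B_m^+a_m^++B_m^-a_m^-+o(\am)\big),
\]
and at the corresponding zero
\[
b_3(f)=\tfrac23N\sqrt{N/\pi}\,\big(B_m^+a_m^+-B_m^-a_m^-+o(\am)\big).
\]
\item[(iii)] For every $m$, on both $c_m^+$ and $c_m^-$,
\[
Q(f,f)=-\tfrac i2N^2I_m\,a_m^+a_m^-+O(N\am^2).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Sommerfeld's solution.} Let $K$ be real with $|K|=N+O(1)$, and put $K'=-3/K$. Choose square roots of $K$ and $K'$, and set
\[
S=\tfrac12\,e_K(z^2)\erfc(-X),\qquad X=\sqrt K\,z+\sqrt{K'}\,\bar z .
\]
For any holomorphic function $G$,
\[
(\partial\bar\partial+3)\big(e_KG(X)\big)=\frac{\sqrt K\sqrt{K'}}{4|z|^2}\,e_K\,(G''+2XG').
\]
So $S$ is a smooth solution of $(\Delta+12)S=0$. Its Taylor coefficients of $z$ and $z^3$ are $\sqrt{K}/\sqrt\pi$ and $\frac23K\sqrt{K}/\sqrt\pi$. Those of $\bar z$ and $\bar z^3$ are $O(N^{-1/2})$.

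Let $S'=S-e_K\mathbf 1_{\{\Real\sqrt Kz>0\}}$. We have $e_K=e^{X^2}e^{\pm2\sqrt3\,i|z|^2}$. For $|\arg X|\le2\pi/3$, the $k$th derivative of $e^{X^2}\erfc X$ is $O((1+|X|)^{-1-k})$. Therefore, on $|w|\le2\varrho$ and off the line $\Real\sqrt Kz=0$,
\begin{equation}\label{E:diffr}
|\nabla_z^kS'|\le CN^{k/2}(1+\sqrt N|z|)^{-1-k}.
\end{equation}

\emph{Step 2: continuing the tails.} Extend $e_{p_m}(w_m)$ downwards across the lower boundary of $C_m$, along the lines $s=\mathrm{const}$. Cut it off between the depths $\varrho/4$ and $\varrho/2$, and extend it by zero. Call the result $\hat u_m^+$. If the level $m$ is not critical, put $u_m^+=\hat u_m^+$.

If the level is critical, $\hat u_m^+$ is discontinuous along rays below the zero, but only inside $|w|\le\varrho/2$. In each sector of $C_m$ at the zero, $e_{p_m}(w_m)$ is a unimodular constant times $e_K(z^2)$, with $K=p_m$. Choose $\sqrt K$ so that $\sqrt Kz>0$ on the central ray of the sector. Let $S_m^+$ be the sum over these sectors of the corresponding multiples of $S$, and put
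\[
u_m^+=\psi_mS_m^++(1-\psi_m)\hat u_m^+ .
\]
Define $u_m^-$ in the same way from $e_{-p_{m-1}}(w_m)$ on $C_{m-1}$, extending upwards.

The functions $u_m^\pm$ are smooth, and $(\Delta+12)u_m^\pm$ vanishes on $|w|<\varrho$. By \eqref{E:diffr} it is $O(N^{-1/2})$ in every $C^k$ norm, since the cut-off in depth contributes only exponentially small terms.

The coefficient of $z$ in $u_m^\pm$ is $\sqrt{N/\pi}\,(B_m^\pm+o(1))$, and that of $z^3$ is $\pm\frac23N\sqrt{N/\pi}\,(B_m^\pm+o(1))$. Here $|B_m^\pm|=1$ for a narrow cylinder. The two sectors of a wide cylinder have opposite values of $\sqrt K$, and their unimodular constants are $1$ and $e^{\pm2\pi i\ell_m'/\ell_0}$. In that case $|B_m^\pm|=|1-e^{2\pi i\ell_m'/\ell_0}|\ne0$. In both cases $B_m^\pm$ does not depend on $N$.

\emph{Step 3: definition of $f$.} Let $f_0=\sum_{m,\pm}\Real(a_m^\pm u_m^\pm)$, multiplied by $1-\psi$ in the transition regions and set to zero on $|t|\le8d$. In the transition regions $f_0=(1-\psi)\mathcal T_m^\pm$, so \eqref{E:theta} gives $Lf_0+4h\theta=\Ot(\eps^8)$ there.

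Let $r$ be $-Lf_0$ outside the transition regions and $0$ inside them. It is supported in $M^{\rm out}$ and is $O(N^{-1/2}\am)$ in every $C^k$ norm. Proposition \ref{P:global} gives $f'$ and $\beta'$, both $\Ot(\am)$, with $Lf'=r+4h\beta'$ and
\begin{equation}\label{E:fprime}
\|f'\|_{C^3(M^{\rm out})}\le CN^{-1/2}\am .
\end{equation}
Put $\tilde f=f_0+f'$. Let $b(m)$ be the value of $b_1(\tilde f)$ at the zero on the level $m$, and define
\[
f=\tilde f-\sum_m\psi_m\varphi_{b(m)},\qquad \beta_1=\beta'-\tfrac14\sum_mL(\psi_m\varphi_{b(m)}).
\]
Then (i) holds, and (ii) follows from Step 2 and \eqref{E:fprime}.

\emph{Step 4: the flux.} We treat $c_m^+$; the other circle is symmetric. In the strip of $C_m$ below $c_m^+$, write $\tilde f=\mathcal T_m^++u$. Both terms are annihilated by $\Delta+12$. On $c_m^+$ we have $f=\tilde f$ and $u=f'$, so $Q(u,u)=O(\am^2)$. Also $Q(\mathcal T_m^+,\mathcal T_m^+)=0$, since it is independent of $t$ and proportional to $e^{2\kappa_mt}$.

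We evaluate the cross term on the lower boundary of $C_m$. This is allowed because $u_w=O(|w|^{-1/2})$ at a zero, for fixed $N$. On that boundary $u=\mathcal T_m^-\mathbf 1_{\lambda_m}+u'$, where $u'$ consists of $f'$ and of terms $\psi_m\Real(aS')$ with $a=O(\am)$. Since $|u'_w||dw|=|u'_z||dz|$, the estimates \eqref{E:diffr} and \eqref{E:fprime} give $\oint(|u'|+|u'_w|)\,ds\le C\am$. Hence
\begin{align*}
2Q(\mathcal T_m^+,u)&=2i\oint(\partial\mathcal T_m^+\,\partial u+3\mathcal T_m^+u)\,ds\\
&=-\tfrac i2\,p_mp_{m-1}I_m\,a_m^+a_m^-+O(N\am^2).
\end{align*}
This proves (iii).
\end{proof}

\section{The main results}\label{S:main}

\subsection*{The nonlinear terms}
For $x\in\Sph^5$ and $v$ in the contact plane at $x$, let $\mathcal J_xv=\overline{x\times v}$. This is a complex structure on the contact plane which anticommutes with $i$, and $\det(x,v,\mathcal J_xv)=|v|^2$. Consider a map $F$ from a Riemann surface $(M,\jj)$, and a function $\beta$, such that
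\begin{equation}\label{E:CR}
F^*\gamma=0,\qquad dF\circ\jj=e^{i\beta}\mathcal J_F\,dF .
\end{equation}
Wherever $dF\neq0$, the map $F$ is a conformal Legendrian immersion with Lagrangian angle $\beta$. The identities \eqref{E:noether} and \eqref{E:dPhi} hold for $F$ with $\theta=\beta$, whether or not $dF$ has zeros.

The following is proved in Appendix \ref{A:pert}.

\begin{prop}\label{P:nonlinear}
Let $f$ and $\beta_1$ be as in Proposition \ref{P:tails}. There is a solution $(F,\jj,\beta)$ of \eqref{E:CR} on $M$, continuous in $y$, with $\beta\in\sk$ and
\[
|\beta-\beta_1|+\|F-Y-V_f-V^\top\|_{C^3}\lesssim\eps^8 .
\]
Here $V^\top=\Ot(\eps^4)$ is tangent to the Clifford torus and is supported in the discs $|w|\le\varrho$. The distance from $\jj$ to the complex structure of the translation surface $M$ is $\lesssim\eps^4$.
\end{prop}

\subsection*{The main theorem}

\begin{theorem}\label{T:main}
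Let $\Sigma$ be as in Lemma \ref{L:base}. For every large $N$ there is a value of $y$ for which the map $F$ of Proposition \ref{P:nonlinear} is a special Legendrian immersion. Its conformal type tends to that of $\Sigma$ as $N\to\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: balancing.} Near $c_m^\pm$ the map $F$ is a reparametrized graph of a function $u$ with $\|u-f\|_{C^2}\lesssim\eps^8$, and $F^*\Phi$ is closed there. Replacing $u$ by $f$ in Lemma \ref{L:flux} and dropping the cubic terms causes an error $\lesssim\eps^{12}$, which is $o(\am^2)$. The terms $\oint d\bar w$ at the two ends of $C_m$ are equal. So Proposition \ref{P:tails}(iii) gives
\begin{equation}\label{E:balance}
\oint_{c_{m+1}^-}F^*\Phi-\oint_{c_m^+}F^*\Phi
=\tfrac{\sqrt3}4N^2\big(I_{m+1}a_{m+1}^+a_{m+1}^--I_ma_m^+a_m^-+o(\am^2)\big).
\end{equation}

We impose the following $2n-1$ complex conditions on $y\in\C^{2n-1}$.
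\begin{itemize}
\item For critical $m$, the component of $\beta$ in $\sk'[m]$ vanishes.
\item For the other $m$, $a_m^+=a_m^-$. For these we set $B_m^\pm=\pm1$.
\item For $0\le m\le n-2$, the left side of \eqref{E:balance} vanishes.
\end{itemize}
Divide by $e^x$ or $e^{2x}$ and by the appropriate constants. By Proposition \ref{P:tails}(ii) and \eqref{E:balance}, the conditions become
\begin{align*}
B_m^+e^{y_m^+}+B_m^-e^{y_m^-}&=o(1)&&(m\in\Z/n),\\
I_{m+1}e^{y_{m+1}^++y_{m+1}^-}-I_me^{y_m^++y_m^-}&=o(1)&&(0\le m\le n-2).
\end{align*}
The right sides are continuous in $y$ and tend to zero uniformly on bounded sets.

The left sides do not depend on $N$. Their vanishing prescribes, modulo $2\pi i$, each difference $y_m^+-y_m^-$ and the successive differences of the sums $y_m^++y_m^-$. Since $y_0^+=0$, they have a nondegenerate common zero. Let $y$ range over a small closed ball about this zero. By Brouwer degree, the conditions have a solution in the ball for all large $N$. We fix such a solution.

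\emph{Step 2: $\beta=0$.} For $m\le n-2$, Stokes' theorem and \eqref{E:dPhi} give $\int f_\xi\sin\beta\,dA=0$ over the part of $C_m$ between $c_m^+$ and $c_{m+1}^-$, for all diagonal $\xi$. On that region $\beta$ equals its component in $\sk[m]$. The pairing of $\sk[m]$ with the diagonal potentials has inverse $\lesssim1$, while $F-Y$ and $\beta$ are exponentially small. So this component vanishes.

Thus $\beta=\beta_0+\beta_*$, with $\beta_0\in\sk_0$ and $\beta_*\in\sk[n-1]$. We now apply \eqref{E:noether}. On the support of $\beta_0$ the diagonal potentials of $F$ are $\lesssim\eps^4$, so they give $|\beta_*|\lesssim\eps^4|\beta_0|$. The off-diagonal potentials give $|\beta_0|\lesssim|\beta_*|$. Hence $\beta=0$.

\emph{Step 3: $dF$ has no zeros.} We have $|dF-dY|\lesssim\eps^4$. Away from the zeros of $\omega$ we have $|dY|\ge N^{-C}$, and near them $|dY|\ge|z|/C$. So only the discs $|z|\le\eps^2$ need to be considered.

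By \eqref{E:sums}, the coordinate $u_w$ on $\Sph^5$ is the function $\mathsf y(x)=i\sum k_j|x_j|^2$, which vanishes on the torus. Proposition \ref{P:nonlinear} therefore gives $\|\mathsf y\circ F-f_w\|_{C^1}\lesssim\eps^8$ near a zero. There $f_w=f_z/2z$ is smooth by \eqref{E:div}, and its differential at $z=0$ is $\frac34b_3(f)\,dz$. Hence
\[
\big|d(\mathsf y\circ F)-\tfrac34b_3(f)\,dz\big|\lesssim\eps^6\qquad\text{for }|z|\le\eps^2 .
\]
By Step 1, $B_m^-a_m^-=-B_m^+a_m^++o(\am)$. So Proposition \ref{P:tails}(ii) gives $|b_3(f)|\ge\am\ge N^{-C}\eps^5$, and $dF\ne0$ on these discs too.

Thus $F$ is a special Legendrian immersion. Being minimal, it is real analytic in isothermal coordinates. Its conformal structure is $\jj$, which tends to that of $\Sigma$.
\end{proof}

Theorem \ref{T:A} follows from Lemma \ref{L:base} and Theorem \ref{T:main}.

\begin{proof}[Proof of Corollary \ref{C:B}]
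The surfaces which are nontrivial unbranched covers form a nowhere dense subset of $\Mg$. For $g\ge3$, so do the surfaces with a nontrivial conformal or anticonformal automorphism. Shrink $\mathcal U$ to avoid these sets, and let $F$ be an immersion given by Theorem \ref{T:main} with conformal type in $\mathcal U$.

Identify two points of the domain when $F$ maps neighbourhoods of them onto the same germ of surface. By real analyticity the quotient map is a covering. It is holomorphic, because the condition $\theta=0$ determines the orientation. It is therefore trivial. So the link is not multiply covered, and the cone determines the Riemann surface.

Congruent cones thus have equal or conjugate conformal types, and density provides infinitely many noncongruent ones. If $g\ge3$, a symmetry of the cone fixes the link pointwise. The link spans $\R^6$, since part of it is close to a fixed open piece of the Clifford torus. So the symmetry is the identity.
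\end{proof}

\appendix

\section{Branched covers of the Clifford torus}\label{A:covers}

We prove Lemma \ref{L:base}. The pairs $(\Sigma,\omega)$ with simple zeros form the principal stratum, which maps onto $\Mg$. The periods of $\omega$ relative to its zeros are local coordinates on this stratum. We use the following theorem of Kontsevich and Zorich \cite{KZ}; see also \cite[\S1]{Zo}.

\begin{quote}
\emph{In every stratum of holomorphic $1$-forms, the forms whose nonsingular horizontal leaves are all closed and fill a single cylinder are dense.}
\end{quote}

Choose such a form over the given open subset of $\Mg$, and rotate it so that $t$ is constant on the closed leaves. The real parts of the absolute periods generate $H_0\Z$, where $H_0$ is the height of the cylinder. All zeros lie on one fibre of $t:\Sigma\to\R/H_0\Z$, which is a four-valent graph. Each of the changes below is a rescaling or an arbitrarily small perturbation.

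\subsection*{Separating the zeros}
Each vertex of the graph has two resolutions, given by the fibres just below it and just above it. Using all lower resolutions gives one circle, and so does using all upper ones. Switching one vertex splits a circle if its two arcs lie on the same circle, and otherwise it joins two circles.

Start from the lower resolutions and switch any vertex, obtaining two circles. Since the final result is connected, some unswitched vertex meets both circles. Switch it to obtain one circle, and repeat. Now raise the zeros by small amounts which increase in the order just found. The regular fibres then alternate between one and two circles.

This property persists under small deformations which fix the real parts of the absolute periods, because $t$ is a Morse function with distinct critical values.

\subsection*{The periods}
Choose a basis of $H_1(\Sigma;\Z)$ whose first element has real period $H_0$ and whose other elements have real period $0$. Multiply $\omega$ by $H/H_0$, where $H$ is a large integer multiple of $2\pi/\sqrt3$. Change the imaginary parts of the absolute periods by $o(H)$ so that they lie in $2\pi\Z$, with those of the second and third basis elements equal to $2\pi$ times a pair of coprime integers. The periods now generate $\Lambda=H\Z+2\pi i\Z$.

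On $\C/\Lambda$, the kernel of $\Delta+12$ is spanned by the functions $e^{i(\sqrt3at+bs)}$ which are $\Lambda$-periodic and have $3a^2+b^2=12$. Periodicity forces $a\in\mathbb Q$ and $b\in\Z$. The only such solutions are $(\pm2,0)$ and $(\pm1,\pm3)$. They give the six off-diagonal Killing potentials.

\subsection*{The kernel on $\Sigma$}
Let $\pi:\Sigma\to\C/\Lambda$ be the branched cover. Move the zeros by setting $\pi_v=\pi+\sum v_m\psi_m$ for small $v\in\C^{2g-2}$, where $\psi_m$ is a cut-off function equal to $1$ near the $m$th zero. In a small ball, the dimension of the complex kernel of $\Delta+12$ attains its minimum on an open set $\mathcal O$. Over $\mathcal O$ the kernels form a smooth vector bundle.

Let $u$ be a local section, and put $\dot u=\partial u/\partial v_m-\psi_mu_w$. This is the derivative of $u$ at a fixed value of $\pi_v$, so it solves the equation away from the $m$th zero. By \eqref{E:div}, it equals $-u_z(0)/2z$ plus a smooth function near that zero. In Green's identity for $u$ and $\dot u$, the only surviving term is a nonzero multiple of $u_z(0)^2$. So $u_z(0)=0$, and $\dot u$ is smooth and lies in the kernel.

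Suppose that the Taylor coefficient of $z^k$ vanishes for all kernel elements and all $v\in\mathcal O$. The coefficient of $z^k$ in $\dot u$ is then $-(k+2)/2$ times that of $z^{k+2}$ in $u$, so the latter vanishes too. By induction and conjugation, all odd pure powers of $z$ and $\bar z$ are absent from $u$.

A solution of $u_{z\bar z}=-12|z|^2u$ is determined by its pure Taylor coefficients. Thus $u$ is even in $z$, and so is a smooth function of $w$ near each zero. Lifting paths to $\Sigma$, we see that a germ of $u$, regarded as a function of $w$, continues analytically along every path in $\C$. It therefore defines a function on $\C$, which is invariant under all periods. Hence $u$ is pulled back from $\C/\Lambda$.

This proves (iii) for all $v\in\mathcal O$. Since $\mathcal O$ is open, we can choose $v$ so that the critical values of $t$ lie in $\mathbb QH$. This gives (ii). \qed

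\section{Perturbation of branched Legendrian maps}\label{A:pert}

We prove Proposition \ref{P:nonlinear}. Near a branch point the perturbed surface is not a graph, so we work with a first-order system for the map itself.

\subsection*{An elliptic system}
Let $dF^H$ be the projection of $dF$ to the contact planes. Introduce an auxiliary real function $\eta$, and the complex structure
\[
\mathcal I=\cos\eta\;e^{i\beta}\mathcal J_F+i\sin\eta
\]
on the contact planes along $F$. Consider the system
\begin{equation}\label{E:system}
dF^H\circ\jj-\mathcal I\,dF^H=0,\qquad F^*\gamma-*d\eta=0,
\end{equation}
where $*dt=ds$ in $\jj$-holomorphic coordinates.

The first equation gives $F^*d\gamma=2\sin\eta\,|F_t^H|^2\,dt\wedge ds$. The second then gives $\Delta\eta=2\sin\eta\,|F_t^H|^2$. If $|\eta|<\pi$ and $dF^H\not\equiv0$, multiplying by $\eta$ and integrating over $M$ shows that $\eta=0$. So it is enough to solve \eqref{E:system} near $Y$.

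Let $\jj_0$ be the complex structure induced by $Y$. It is the flat one outside the transition regions, and is within $\Ot(\eps^4)$ of it inside them. Write $F=(Y+V)/|Y+V|$, with $V$ tangent to $\Sph^5$. Describe $\jj$ by a Beltrami differential $\mu$ relative to $\jj_0$ which vanishes on the discs $|w|<\varrho/2$. The unknown is
\[
\mathbf u=(\eta,V,\mu,\beta)\in H^6\times H^6\times H^5\times\sk .
\]

The left side of the first equation in \eqref{E:system} is antilinear with respect to $\jj$ and $\mathcal I$. We project it to the fixed bundle of maps which are antilinear with respect to $\jj_0$ and $e^{i\theta}\mathcal J_Y$. For small $\mathbf u$ this projection is injective. The system becomes $\mathcal P(\mathbf u)=0$, where $\mathcal P$ is a smooth map into $H^5$ whose second derivative is $\lesssim1$ on a ball of radius $N^{-C}$.

The map $\mathcal P$ makes sense for any small function $\beta$, and it vanishes at $(0,0,0,\theta)$. Let $\mathcal D$ be its derivative at that point, and let $\mathcal D_0$ be the restriction of $\mathcal D$ to $(\eta,V)$. Then $\mathcal D_0$ is a real-linear Cauchy--Riemann operator with coefficients $\Ot(1)$. On the discs $|w|<\varrho$ it does not depend on $N$ or $y$, up to the action of the diagonal subgroup.

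\subsection*{A right inverse}
We solve $\mathcal D\mathbf u=(S_1,S_2)$, at first allowing a fixed loss of derivatives and a small error.

\emph{Step 1.} A Cauchy--Riemann operator on a disc has a bounded right inverse. Solving on $|w|<\varrho$ and cutting off, we may assume that $S_1$ and $S_2$ vanish on $|w|<\varrho/2$.

\emph{Step 2.} The tangent planes of $Y$ extend smoothly over the zeros, as tangent planes of the torus. So $S_1$ has a tangential and a normal part. Let $\mathcal E=F_s^H-\mathcal IF_t^H$. The normal part of the first equation is measured by the two quantities
\begin{align*}
\Imag\langle\mathcal E,F_t\rangle&=\tfrac12d\gamma(F_t,F_s)-\sin\eta\,|F_t^H|^2,\\
\Imag\big(e^{-i\beta}\det(F,F_t,\mathcal E)\big)&=\Imag\big(e^{-i\beta}\det(F,F_t,F_s)\big).
\end{align*}
Take $V=i(\varphi Y+dY(Z))$. By \eqref{E:var}, the linearized second equation and the normal part of the linearized first equation read
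\begin{gather*}
d\varphi-2Z^\flat-*d\eta=S_2,\\
-dZ^\flat-\eta\,dA=s_1\,dA,\qquad 3\varphi+\dv Z-\beta=s_2 ,
\end{gather*}
where $s_1$ and $s_2$ are determined by the normal part of $S_1$. We use the first line to define $Z$. The other two equations become
\[
\tfrac12d{*}d\eta-\eta\,dA=s_1\,dA-\tfrac12dS_2,\qquad \tfrac12(\Delta_Y+6)\varphi-\beta=s_2+\tfrac12\dv S_2 .
\]

The equation for $\eta$ is coercive, so it has a solution with polynomial bounds. In the equation for $\varphi$ we replace $\frac12(\Delta_Y+6)$ by $L/4h$, which causes a relative error $\lesssim\eps^4$, and we apply Proposition \ref{P:global}.

Near a zero, the coefficients of $dY(Z)$ in a smooth frame are constant multiples of the real and imaginary parts of $(\varphi+i\eta)_z/z$. Subtract from $\varphi$ the function $\psi_m\varphi_b$ which makes $(\varphi+i\eta)_z$ vanish at the zero, and change $\beta$ by the corresponding element of $\sk'[m]$. By \eqref{E:div}, $V$ is now smooth across the zero, with bounds given by interior estimates.

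\emph{Step 3.} It remains to remove the tangential part of the first equation. Near a zero, the variation of $Y_0(w+\xi)$ in the complex function $\xi$ stays in the torus. Its only contribution to $\mathcal D$ is a constant multiple of $\xi_{\bar z}\,d\bar z$ in the tangential part. We solve for $\xi$ on $|w|<\varrho$ and cut off. The rest of the tangential part is supported in $|w|\ge\varrho/2$. There $|dY|^{-1}\lesssim1$, and we remove it pointwise by the choice of $\mu$.

\emph{Step 4.} To recover the lost derivatives, let $S\in H^5$ and solve $(\mathcal D_0\mathcal D_0^*+1)S'=S$. Then $\|S'\|_{H^7}\lesssim\|S\|_{H^5}$ and $S=\mathcal D_0(\mathcal D_0^*S')+S'$. Repeating this a fixed number of times replaces $S$ by a source as smooth as Steps 1--3 require, with polynomial bounds.

We obtain an operator of norm $\lesssim1$ which inverts $\mathcal D$ on the right up to an error of norm $\lesssim\eps^4$. A Neumann series gives an exact right inverse $\mathcal R$, of norm $\lesssim1$ and continuous in $y$.

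\subsection*{Proof of Proposition \ref{P:nonlinear}}
Since $b_1(f)=0$ at each zero, $V_f$ is smooth by \eqref{E:div}. Step 3 provides $V^\top$ and $\mu_1$, both $\Ot(\eps^4)$, such that $\mathcal D(0,V_f+V^\top,\mu_1,\beta_1-\theta)$ has no tangential part. By \eqref{E:var} and Proposition \ref{P:tails}(i), its other parts are $\Ot(\eps^8)$.

Hence $\mathbf u_1=(0,V_f+V^\top,\mu_1,\beta_1)$ satisfies $\|\mathbf u_1\|\lesssim\eps^4$ and $\|\mathcal P(\mathbf u_1)\|\lesssim\eps^8$. For a suitable $C$ and all large $N$, the map $S\mapsto S-\mathcal P(\mathbf u_1+\mathcal RS)$ is a contraction of the ball of radius $N^C\eps^8$ in $H^5$. Its fixed point depends continuously on $y$ and gives the required solution. \qed

\end{document}
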